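\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pv}{pv}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\title[Rough singular integrals in the plane]{The $L^p$ range of rough singular integrals in the plane under the Grafakos--Stefanov condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to the endpoints, the exponents $p$ for which the Grafakos--Stefanov condition implies $L^p$ boundedness of a rough singular integral in the plane. The main step is an $L^4$ estimate for backprojections with finitely many angles. We also show that the smaller range of Fan, Guo and Pan is the largest open interval valid in all dimensions.
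\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper is about the $L^p$ boundedness of
\begin{equation}\label{T}
T_\Omega f(x)=\pv\int_{\R^n}\frac{\Omega(y/|y|)}{|y|^n}f(x-y)\dd y,
\end{equation}
where $\Omega\in L^1(S^{n-1})$ has mean value zero and satisfies
\begin{equation}\label{GS}
\sup_{\xi\in S^{n-1}}\int_{S^{n-1}}|\Omega(\theta)|\Big(\log\frac1{|\xi\cdot\theta|}\Big)^{\beta}\dd\theta<\infty
\end{equation}
with some $\beta>1$. The condition is that of Grafakos and A.~Stefanov \cite{GS}, who write $\beta=1+\alpha$. With $\beta=1$, it already makes the multiplier of $T_\Omega$ bounded. A larger $\beta$ gives boundedness for an interval of exponents around $2$, and the problem, going back to \cite{GS,GS2}, is to find that interval.

We solve it for $n=2$, up to the endpoints. Set
\begin{equation}\label{pb}
p_\beta=\begin{cases}2\beta/(2-\beta),&1<\beta\le4/3,\\ 3\beta,&\beta\ge4/3.\end{cases}
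\end{equation}
We prove that $T_\Omega$ and its maximal truncation are bounded on $L^p(\R^2)$ for $p_\beta'<p<p_\beta$, see Theorem~\ref{thm_main}. Outside the closure of that interval, boundedness can fail. In $\R^n$, we show that it can fail for $p>(2+\frac1{n-1})\beta$, see Theorem~\ref{thm_ex}. We do not decide the endpoints, nor the exact range in a fixed dimension $n\ge3$.

Our point of view has a parallel in the work of P.~Stefanov \cite{S} on tomography with finitely many angles. There, the angular integral in the filtered backprojection is replaced by a finite sum. The result is a Fourier multiplier carried by finitely many lines, and it splits into the exact answer plus aliasing terms, which become visible above the Nyquist frequency. Here, at frequencies $2^N$ times higher than its own scale, a dyadic piece of \eqref{T} is an average of backprojections with $m\approx N^\beta$ angles. Those are so undersampled that the whole problem is to measure the aliasing. We do that by splitting sums over the angles into their means and oscillating terms with separated spectra. The main observation, Lemma~\ref{lemma_pos}, is that such a splitting exists for nonlinear expressions in the \emph{moduli} of the backprojected functions. It leads to a loss of $m^{1/4}$ in $L^4$, where interpolation would give $m^{1/2}$.

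In \cite{GS}, boundedness was proved for $(\beta+1)'<p<\beta+1$. Fan, Guo and Pan \cite{FGP} extended this to $(2\beta)'<p<2\beta$ in every dimension, and we are not aware of any later enlargement of that range. Note that $p_\beta>2\beta$ for all $\beta>1$. Grafakos, Honz\'{\i}k and Ryabogin \cite{GHR} gave counterexamples for $\beta<2$ and $p>2\beta/(2-\beta)$. Honz\'{\i}k \cite{H} worked in the plane with a condition weaker than \eqref{GS}; he proved boundedness in the range of \cite{FGP} and gave a counterexample for $p>3\beta$. Thus both numbers in \eqref{pb} have appeared before as obstructions. What is new is that there are no others, and that the range of \cite{FGP} becomes sharp as $n\to\infty$.

Several ideas below are borrowed. Solymosi \cite{So} used in the sum-product problem the fact that sums of points on consecutive rays fill disjoint sectors, and Lemma~\ref{lemma_pos} is an analytic form of his argument. Separating the low frequencies of $|g|^2$ from the high ones, and pruning concentrated parts, are familiar from the high-low method \cite{GSW,GMW}. The decomposition of $T_\Omega$ is that of \cite{DR}, with frequency blocks of doubling length as in \cite{HRT}. Passing from one scale to many widely separated ones is in the spirit of \cite{Ca,Se}.

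\section{Preliminaries}
\subsection{Notation}
We write $a\lesssim b$ for $a\le Cb$. The constants may depend on the exponents, on $\eps$, and on functions which have been fixed, but never on the parameters $m$, $h$, $N$. The spectrum of a function is the support of its Fourier transform. If $B$ is a square, $cB$ is the concentric square dilated by $c$. We denote by $\M$ the Hardy--Littlewood maximal operator and by $\M_\theta$ the one-dimensional one in the direction $\theta$. The known results we rely on are stated in the Appendix.

\subsection{The class of kernels}
Let $\G_\beta$ be the Banach space of mean zero functions $\Omega$ satisfying \eqref{GS}, normed by $\|\Omega\|_1$ plus the left-hand side of \eqref{GS}. Let $n=2$. Choosing $\xi$ normal to the midpoint of an arc $J\subset S^1$, we see that every $\Omega\in\G_\beta$ satisfies
\begin{equation}\label{arc}
\int_J|\Omega|\dd\theta\le C\Big(\log\frac1{|J|}\Big)^{-\beta}\quad\text{for all arcs with $|J|\le1/2$}.
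\end{equation}
This is all we need for the positive result.

\subsection{Finitely many angles}
Set $\omega(\varphi)=(\cos\varphi,\sin\varphi)$ and $\omega^\perp=(-\omega_2,\omega_1)$. In sections \ref{sec_local} and \ref{sec_bp}, the directions $\omega_j=\omega(\varphi_j)$, $j=1,\dots,m$, are subject to the following.

\begin{assumption}\label{A}
The number $h\le1/2$ is a power of $2$, we have $\varphi_{j+1}-\varphi_j\ge h$ for all $j$, and $\varphi_m-\varphi_1\le\pi/4$.
\end{assumption}

In particular, $mh\le2$. The angles need not be equally spaced, and in the application $h$ is exponentially small in a power of $m$. For that reason, we cannot afford to lose even a factor $\log(1/h)$.

A backprojection with these angles is a sum of ridge functions
\begin{equation}\label{ridge}
g_j(x)=G_j(x\cdot\omega_j),\qquad\text{and we set}\quad S=\Big(\sum_j|g_j|^2\Big)^{1/2}.
\end{equation}
The spectrum of $g_j$ lies on the line $\R\omega_j$, compare with \cite[Theorem~3.2]{S}. We put $L=\log(2m)$.

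\section{Sums of ridge functions, a local view}\label{sec_local}
\subsection{Evenly spread profiles}
We begin with an inequality involving no cancellation in the $g_j$ at all.

\begin{lemma}\label{lemma_pos}
Let Assumption~\ref{A} hold, and let $1<q\le2$. Assume that
\begin{equation}\label{spread}
\int_s^{s+1}|G_j|^{2q}\le d_j^q\quad\text{for all $s\in\R$},
\end{equation}
where $d_j>0$, and set $d=\sum d_j$. Then for every square $B$ of side $1/h$,
\begin{equation}\label{pos}
\int_B\Big(\sum_j|g_j|-S-CL\sqrt{md}\Big)_+^4\dd x\le CL^4md^2|B|,
\end{equation}
with $C$ depending on $q$ only.
\end{lemma}

\begin{proof}
Put $v_j=|G_j|^2$. Cutting $v_j$ off outside a large interval and mollifying it preserves \eqref{spread}. By Fatou's lemma, we may therefore assume $0\le v_j\in C_0^\infty(\R)$.

We first majorize $v_j$ by the real part of a function with a one-sided spectrum. Fix a real $\kappa\in C^\infty(\R)$ with $\kappa(\tau)=0$ for $\tau\le1$ and $\kappa(\tau)=1$ for $\tau\ge2$. Then $2\re\kappa(D)v_j=v_j-\psi*v_j$, where $\hat\psi(\tau)=1-\kappa(\tau)-\kappa(-\tau)$ is in $C_0^\infty$. By \eqref{spread}, $|\psi*v_j|\le(c-1)d_j$ with an absolute constant $c>1$. The bounded function $W_j=cd_j+2\kappa(D)v_j$ then satisfies
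\begin{equation}\label{W}
\re W_j\ge v_j+d_j,\qquad \int_s^{s+1}|W_j|\lesssim d_j\quad\text{for all $s$}.
\end{equation}
For the second inequality, apply the $L^q$ boundedness of $\kappa(D)$ to the part of $v_j$ in $[s-1,s+2]$. For the rest of $v_j$, use that the kernel of $\kappa(D)$ is $O(t^{-2})$ for $|t|\ge1$.

For a set $I$ of consecutive indices, put
\[
v_I(x)=\sum_{j\in I}v_j(x\cdot\omega_j),\qquad w_I(x)=\sum_{j\in I}W_j(x\cdot\omega_j),\qquad d_I=\sum_{j\in I}d_j.
\]
Let $\Gamma_I$ be the closed convex hull of the rays $\{\tau\omega_j;\ \tau\ge1\}$, $j\in I$. It is closed under addition, and $w_I-cd_I$ is the inverse Fourier transform of a finite measure on $\Gamma_I$. By Assumption~\ref{A}, $|\xi|\ge1/2$ on $\Gamma_I$, and
\begin{equation}\label{sep}
\operatorname{dist}(\Gamma_I,\Gamma_{I'})\ge h/4\quad\text{when $I\cap I'=\emptyset$}.
\end{equation}

Call the non-empty sets $\{1,\dots,m\}\cap(i2^k,(i+1)2^k]$, $i\in\Z$, blocks of level $k$. Let $\mathcal I_k$ consist of the blocks $I$ of level $k\ge1$ which are unions of two distinct blocks $I^-$, $I^+$ of level $k-1$. Only $O(L)$ of the $\mathcal I_k$ are non-empty. For $I\in\mathcal I_k$, define
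\[
a_I=(d_{I^-}d_{I^+})^{1/4},\qquad U_I=\sqrt{w_{I^-}}\sqrt{w_{I^+}},\qquad Z_I=U_I-ca_I^2,
\]
with the principal branch of the root. We need three properties of these functions.

First, since $\cos^2\frac{a+b}2\ge\cos a\cos b$, we get from \eqref{W} that
\begin{equation}\label{U}
\re U_I\ge(\re w_{I^-}\re w_{I^+})^{1/2}\ge(v_{I^-}v_{I^+})^{1/2}.
\end{equation}

Second, the values of $w_{I^\pm}$ and the numbers $cd_{I^\pm}$ lie in a compact disk in $\re z>0$, on which $\sqrt z$ is a uniform limit of polynomials. Since $\Gamma_I+\Gamma_I\subset\Gamma_I$, it follows that $Z_I$ is a uniform limit of inverse Fourier transforms of finite measures on $\Gamma_I$. Let $x_B$ be the center of $B$. Put $\chi(x)=\chi_0(h(x-x_B))$, where $\chi_0$ is a fixed Schwartz function with spectrum in $|\xi|\le1/10$ and $|\chi_0|\ge1$ on the unit disk. By \eqref{sep}, the functions $\chi Z_I$, $I\in\mathcal I_k$, have disjoint spectra, so they are orthogonal in $L^2(\R^2)$.

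Third, let $i\ne j$. Tile the plane by the parallelograms on which $x\cdot\omega_i$ and $x\cdot\omega_j$ run over unit intervals. Their diameters are $O(1/h)$, and by \eqref{W}, the mean of $|W_i(x\cdot\omega_i)W_j(x\cdot\omega_j)|$ over each one is $O(d_id_j)$. Summing over $i\in I^-$, $j\in I^+$, and using $|U_I|^2=|w_{I^-}||w_{I^+}|$ and the decay of $\chi_0$, we get
\begin{equation}\label{Z}
\|\chi Z_I\|_2^2\lesssim a_I^4|B|.
\end{equation}

We combine these now. We have $\sqrt a+\sqrt b-\sqrt{a+b}\le(ab)^{1/4}$ for $a,b\ge0$. Telescoping over the levels gives
\begin{equation}\label{tele}
\sum_j|g_j|\le S+\sum_kX_k,\qquad X_k:=\sum_{I\in\mathcal I_k}(v_{I^-}v_{I^+})^{1/4}.
\end{equation}
Fix $k$, and let all sums run over $\mathcal I_k$. Then $\sum a_I^2\le d$, hence $a:=\sum a_I\le\sqrt{md}$. By the Cauchy--Schwarz inequality and \eqref{U},
\[
X_k^2\le a\sum a_I^{-1}\re U_I\le ca^2+a\Big|\sum a_I^{-1}Z_I\Big|.
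\]
Since $(X_k-\sqrt c\,a)_+^2\le(X_k^2-ca^2)_+$, the orthogonality and \eqref{Z} imply
\[
\int_B\big(X_k-\sqrt{cmd}\,\big)_+^4\le a^2\sum a_I^{-2}\|\chi Z_I\|_2^2\lesssim a^2\sum a_I^2|B|\le md^2|B|.
\]
Now \eqref{pos} follows from \eqref{tele} and the triangle inequality.
\end{proof}

\begin{remark}
Let each $G_j$ be the indicator of a set occupying at most $1/m$ of every unit interval. Pairwise independence shows that the points where half of the $g_j$ equal one have density $O(m^{-2})$. The lemma improves this to $O(m^{-3+\eps})$. This is where the factor $2$ in \cite{FGP} turns into the factor $3$ in \eqref{pb}.
\end{remark}

\subsection{Oscillating profiles}
Next we drop \eqref{spread}, and ask instead that the profiles oscillate on a very small scale.

\begin{theorem}\label{thm_rev}
For every $\eps>0$ there is an integer $M\ge3$ with the following property. Let Assumption~\ref{A} hold, and let each $G_j\in L^4_{\rm loc}(\R)$ have zero integral over every dyadic interval of length $h^M$. Then for every unit square $B_0$,
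\begin{equation}\label{rev}
\Big\|\sum_jg_j\Big\|_{L^4(B_0)}\lesssim m^{1/4+\eps}\|S\|_{L^4(6B_0)}.
\end{equation}
\end{theorem}

\begin{proof}
We can assume $\eps\le1$, and it suffices to get \eqref{rev} with $2\eps$ in place of $\eps$. Put $q=1+\eps$, $i_0=\lceil8/\eps\rceil$ and $M=i_0+2$.

Let $D_{j,i}(s)$ be the mean of $|G_j|^{2q}$ over the dyadic interval of length $h^i$ containing $s$. For $1\le i\le i_0$, let $Y_j^i$ be the set of $s$ for which $i$ is the least positive integer with
\begin{equation}\label{stop}
D_{j,i+1}(s)\le m^\eps D_{j,i}(s).
\end{equation}
It is a union of dyadic intervals of length $h^{i+1}$. Let $Y_j^\infty$ be the rest of $\R$. Set $G_j^i=G_j\mathbf 1_{Y_j^i}$ and $g_j^i(x)=G_j^i(x\cdot\omega_j)$. We estimate $\sum_jg_j^i$ for each $i$ separately.

Consider $i=\infty$ first. On $Y_k^\infty$ we have $D_{k,i_0+1}>m^8D_{k,1}$. Therefore $Y_k^\infty$ has density at most $m^{-8}$ in each dyadic interval of length $h$, and at most $3m^{-8}$ in each interval of length at least $h$. Let $j\ne k$. On a segment of length $2$ parallel to $\omega_j^\perp$, the function $g_j$ is constant, while $x\cdot\omega_k$ runs over an interval of length at least $h$. Hence
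\[
\int_{B_0}|g_j|^4\,\mathbf 1_{Y_k^\infty}(x\cdot\omega_k)\dd x\lesssim m^{-8}\int_{6B_0}S^4.
\]
Distinguishing whether one or more than one term is non-zero, we have
\[
\Big|\sum_jg_j^\infty\Big|\le S+\sum_{j\ne k}|g_j|\,\mathbf 1_{Y_k^\infty}(x\cdot\omega_k).
\]
Thus $\|\sum_jg_j^\infty\|_{L^4(B_0)}\lesssim\|S\|_{L^4(6B_0)}$.

Now fix $i\le i_0$, put $u=\sum_jg_j^i$, and tile $B_0$ by squares $B$ of side $h^i$. For one such $B$, let
\[
e_j=\Big(\frac1{|6B|}\int_{6B}|g_j|^{2q}\Big)^{1/q},\qquad e=\sum_je_j.
\]
Indices with $e_j=0$ can be discarded. By H\"older's inequality, and because $\sum|g_j|^{2q}\le S^{2q}$,
\begin{equation}\label{e}
e^2|B|\lesssim m^{2\eps}\int_{6B}S^4.
\end{equation}
Let $\mathcal J_j$ be the union of the dyadic intervals of length $h^i$ which meet $\{x\cdot\omega_j;\ x\in2B\}$. Since $g_j$ is a ridge function, $D_{j,i}\lesssim e_j^q$ on $\mathcal J_j$. By \eqref{stop}, the mean of $|G_j^i\mathbf 1_{\mathcal J_j}|^{2q}$ over any interval of length $h^{i+1}$ is at most $d_j^q$, with $d_j=Cm^\eps e_j$. We apply Lemma~\ref{lemma_pos} with $h^{i+1}$ as the unit of length. With $d=Cm^\eps e$ and $\lambda=CL\sqrt{md}$, it gives
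\[
\int_B(|u|-S-\lambda)_+^4\lesssim L^4md^2|B|.
\]
Where $|u|>2\lambda$, we have $|u|\le2(|u|-S-\lambda)_++2S$. Elsewhere, $|u|^4\le4\lambda^2|u|^2$. Therefore,
\begin{equation}\label{u4}
\int_B|u|^4\lesssim\lambda^2\int_B|u|^2+L^4md^2|B|+\int_BS^4.
\end{equation}

The oscillation is needed for the first term only. Choose a smooth $0\le\chi\le1$ supported in $2B$, equal to one on $B$, with $|\nabla\chi|\lesssim h^{-i}$. The function $G_k^i$ still has zero integral over each dyadic interval of length $h^M$. It thus has a primitive $H_k$ vanishing at the endpoints of those intervals, and
\[
\|H_k(x\cdot\omega_k)\|_{L^2(2B)}\lesssim h^M(e_k|B|)^{1/2}.
\]
For $j\ne k$, integrate by parts in the direction $\omega_j^\perp$, along which $g_j^i$ is constant. Since $|\omega_j^\perp\cdot\omega_k|\ge h/2$,
\[
\Big|\int\chi\,g_k^i\,\overline{g_j^i}\Big|\lesssim h^{M-i-1}(e_je_k)^{1/2}|B|\le h(e_je_k)^{1/2}|B|.
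\]
As $mh\le2$, this yields $\int_B|u|^2\lesssim e|B|$. By \eqref{e} and \eqref{u4},
\[
\int_B|u|^4\lesssim L^4m^{1+4\eps}\int_{6B}S^4.
\]
It remains to sum over $B$, using the bounded overlap of the squares $6B\subset6B_0$.
\end{proof}

\section{Backprojection with finitely many angles, a high frequency view}\label{sec_bp}
Fix $\phi\in C_0^\infty(\R)$, and set
\[
A_\omega f(x)=\int f(x-t\omega^\perp)\phi(t)\dd t.
\]
With $\phi=1$, this would be the Radon transform of $f$ on the line through $x$ normal to $\omega$. Thus $\sum c_jA_{\omega_j}f$ is a localized, weighted backprojection with $m$ angles.

\begin{theorem}\label{thm_bp}
For every $\eps>0$ there is an integer $M'$ such that under Assumption~\ref{A},
\begin{equation}\label{bp}
\Big\|\sum_{j=1}^mc_jA_{\omega_j}f\Big\|_4\lesssim m^{1/4+\eps}\|f\|_4
\end{equation}
for all $|c_j|\le1$ and all $f\in\mathcal S(\R^2)$ with spectrum in $|\xi|\ge h^{-M'}$.
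\end{theorem}

\begin{proof}
Take $M$ from Theorem~\ref{thm_rev} and $M'=M+3$. Again, we prove \eqref{bp} with a multiple of $\eps$. Fix an even $\eta\in\mathcal S(\R)$ with integral one and spectrum in $[-1,1]$, and write $\eta_r=r^{-1}\eta(\cdot/r)$. Since $\|\phi-\phi*\eta_h\|_1\lesssim h\lesssim1/m$, it is enough to estimate the sum of
\[
u_j(x)=c_j\int f(x-t\omega_j^\perp)(\phi*\eta_h)(t)\dd t.
\]
On the spectrum of $u_j$ we have $|\xi\cdot\omega_j^\perp|\le1/h$ and $|\xi|\ge h^{-M'}$, hence
\begin{equation}\label{cone}
|\xi\cdot\omega_j^\perp|\le h|\xi|/4,\qquad|\xi\cdot\omega_j|\ge h^{-M'}/2.
\end{equation}

We start with the square function. The first inequality in \eqref{cone} defines $m$ double sectors, disjoint away from the origin. Let $\Pi_j$ be the Fourier projections on them. We can replace $f$ by $\Pi_jf$ in the definition of $u_j$, and $|\phi*\eta_h|\lesssim(1+|t|)^{-2}$. Therefore, for $0\le b\in L^2$,
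\[
\int\sum_j|u_j|^2\,b\lesssim\int\sum_j|\Pi_jf|^2\,\max_k\M_{\omega_k^\perp}b.
\]
By \eqref{katz}, \eqref{conical} and duality,
\begin{equation}\label{sq}
\Big\|\Big(\sum_j|u_j|^2\Big)^{1/2}\Big\|_4\lesssim m^\eps\|f\|_4.
\end{equation}

Next we approximate $u_j$ locally by ridge functions. Write $x=s\omega_j+t\omega_j^\perp$. Let $E$ be the operator averaging in $s$ over the dyadic intervals $J$ of length $\ell=h^{M+1}$, with $t$ fixed. By \eqref{cone}, the convolution in $s$ with $\eta_r$, $r=4h^{M'}$, annihilates $u_j$. So $E$ acts on $u_j$ as the operator with kernel
\[
\ell^{-1}(\mathbf 1_J-\mathbf 1_J*\eta_r)(s'),\qquad s\in J.
\]
The integral of its modulus is $O(r/\ell)$ in $s'$, and $O(1)$ in $s$. By Schur's test,
\[
\|Eu_j\|_4\lesssim(r/\ell)^{3/4}\|u_j\|_4\lesssim h\|f\|_4.
\]
Put $\tilde u_j=u_j-Eu_j$. Since $\partial_t$ commutes with $E$ and can be moved to $\phi$, we also have $\|\partial_t\tilde u_j\|_4\lesssim\|f\|_4$.

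Tile the plane by squares $B$ of side $h$. Let $G_{j,B}(s)$ be the mean of $\tilde u_j$ in $t$ over the projection of $6B$ to the $t$-axis, and let $g_{j,B}(x)=G_{j,B}(x\cdot\omega_j)$. The Poincar\'e inequality in $t$ bounds $\|\tilde u_j-g_{j,B}\|_{L^4(6B)}$ by $Ch\|\partial_t\tilde u_j\|_{L^4(12B)}$. Hence
\begin{equation}\label{freeze}
\Big(\sum_B\|u_j-g_{j,B}\|_{L^4(6B)}^4\Big)^{1/4}\lesssim h\|f\|_4.
\end{equation}
Each $G_{j,B}$ has zero integral over the dyadic intervals of length $h^{M+1}$. After a dilation by $1/h$, Theorem~\ref{thm_rev} applies to $\sum_jg_{j,B}$ on $B$. We sum the fourth powers over $B$ and use \eqref{freeze} on both sides of \eqref{rev} to get
\[
\Big\|\sum_ju_j\Big\|_4\lesssim m^{1/4+\eps}\Big(\Big\|\Big(\sum_j|u_j|^2\Big)^{1/2}\Big\|_4+mh\|f\|_4\Big).
\]
Together with \eqref{sq}, this proves the theorem.
\end{proof}

\section{The singular integral, boundedness}
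Let
\[
T_\Omega^*f(x)=\sup_{0<r<R}\Big|\int_{r<|y|<R}\frac{\Omega(y/|y|)}{|y|^2}f(x-y)\dd y\Big|.
\]

\begin{theorem}\label{thm_main}
Let $\beta>1$. Let $\Omega\in L^1(S^1)$ have mean value zero and satisfy \eqref{arc}, which is the case for $\Omega\in\G_\beta$. Then $T_\Omega$ and $T_\Omega^*$ are bounded on $L^p(\R^2)$ for $p_\beta'<p<p_\beta$.
\end{theorem}

Choose $0\le\phi\in C_0^\infty((1/2,2))$ with $\sum_k2^{-k}\phi(2^{-k}r)=1/r$ for $r>0$. Define $\sigma_k\in L^1(\R^2)$ by
\[
\sigma_k*f(x)=\int_{S^1}\Omega(\theta)\int f(x-2^kt\theta)\phi(t)\dd t\dd\theta.
\]
The kernel of $T_\Omega$ is $\sum\sigma_k$, and $\sigma_k$ is supported in $|y|\le2^{k+1}$. Also,
\begin{equation}\label{rot}
|\sigma_k*f|\lesssim\M_\Omega f:=\int_{S^1}|\Omega(\theta)|\,\M_\theta f\dd\theta,
\end{equation}
and $\M_\Omega$ is bounded on $L^r$, $1<r<\infty$, by Minkowski's inequality. We treat one scale first, then widely separated scales, and then all of them.

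\subsection{One scale}
This is where the angular integral is replaced by finitely many angles.

\begin{lemma}\label{lemma_one}
Let $N\ge4$ and $\eps>0$. Then

(a) $|\hat\sigma_k(\xi)|\lesssim N^{-\beta}$ for $|\xi|\ge2^{N-k-1}$;

(b) $\|\sigma_k*f\|_4\lesssim N^{-3\beta/4+\eps}\|f\|_4$ for $f\in\mathcal S$ with spectrum in $|\xi|\ge2^{N-k}$.
\end{lemma}

\begin{proof}
By scaling, we can take $k=0$. We have $\hat\sigma_0(\xi)=\int\Omega(\theta)\hat\phi(\xi\cdot\theta)\dd\theta$. The directions with $|\xi\cdot\theta|\le2^{-N/2}|\xi|$ contribute $O(N^{-\beta})$ by \eqref{arc}. The others contribute $O(2^{-N/2})$. This proves (a).

In (b), we can assume $N\ge M'$, with $M'$ as in Theorem~\ref{thm_bp}. Put
\[
h=2^{-\lfloor N/M'\rfloor},\qquad m=\lceil N^\beta\rceil.
\]
Cut $S^1$ into eight equal arcs, cut each of them into consecutive arcs $J$ of length $h$ (the last one may be shorter), and separate the even $J$'s from the odd ones. It suffices to integrate over one of the resulting sixteen families. By \eqref{arc}, the numbers $\mu_J=\int_J|\Omega|$ satisfy $\mu_J\le C_1/m$ and $\sum\mu_J\le C_1$ with $C_1$ independent of $N$. We discard the arcs with $\mu_J=0$.

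Let $\theta_J=\omega_J^\perp$ be a random point of $J$ with density $|\Omega|/\mu_J$, and let $c_J=\Omega(\theta_J)/|\Omega(\theta_J)|$. Our part of $\sigma_0*f$ is the expectation of $\sum_J\mu_Jc_JA_{\omega_J}f$. The vector $(m\mu_J/C_1)_J$ belongs to the polytope $\{0\le x_J\le1,\ \sum x_J\le m\}$, whose vertices are vectors of zeros and ones with at most $m$ ones. Thus that expectation is $C_1/m$ times an average of sums $\sum c_JA_{\omega_J}f$ with at most $m$ terms. The directions in each sum satisfy Assumption~\ref{A}, and $h^{-M'}\le2^N$. Theorem~\ref{thm_bp} gives the bound $Cm^{-3/4+\eps}\|f\|_4$, which is (b) after renaming $\eps$.
\end{proof}

\subsection{Separated scales}
Fix $\zeta\in C_0^\infty(\R^2)$ equal to one for $|\xi|\le1$ and to zero for $|\xi|\ge2$, and let $P_k=\zeta(2^kD)$. We assume from now on that $\hat f\in C_0^\infty(\R^2\setminus0)$. For $N\ge4$ and a residue class $\mathcal K$ of the integers modulo $3N$, set
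\[
f_k=(P_{k-2N}-P_{k-N})f,\qquad F_k=\sigma_k*f_k,\qquad T_{N,\mathcal K}f=\sum_{k\in\mathcal K}F_k.
\]
The sum is finite, and $f_k$, $F_k$ have spectra in the annuli
\begin{equation}\label{ann}
2^{N-k}\le|\xi|\le2^{2N-k+1},
\end{equation}
which are disjoint for $k\in\mathcal K$. Define
\[
\gamma(p)=\gamma(p')=\min\Big(\frac12+\frac1p,\ \frac3p\Big),\qquad2\le p<\infty.
\]
By \eqref{pb}, $\beta\gamma(p)>1$ exactly when $p_\beta'<p<p_\beta$.

\begin{lemma}\label{lemma_sep}
For $1<p<\infty$ and $\eps>0$, we have $\|T_{N,\mathcal K}f\|_p\lesssim N^{-\beta\gamma(p)+\eps}\|f\|_p$.
\end{lemma}

\begin{proof}
For $p=2$, this follows from Lemma~\ref{lemma_one}(a). By \eqref{rot}, \eqref{LP} and \eqref{FS}, the norm of $T_{N,\mathcal K}$ on $L^r$ is $O(1)$ for each $1<r<\infty$. It is then enough to prove the lemma for $p=4$. Indeed, the cases $2<p<4$ and $p>4$ follow by interpolation, with $r$ large in the latter, and the case $p<2$ follows by duality.

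Let $Q=(\sum_{\mathcal K}|F_k|^2)^{1/2}$. By \eqref{LP}, we have to estimate
\[
\|Q\|_4^4=\sum_k\|F_k\|_4^4+2\sum_{k<l}\|F_lF_k\|_2^2,\qquad k,l\in\mathcal K.
\]
By \eqref{LP} again, $\sum\|f_k\|_4^4\lesssim\|f\|_4^4$. So the first sum is $O(N^{-3\beta+4\eps})\|f\|_4^4$ by Lemma~\ref{lemma_one}(b).

In the second sum, $l\ge k+3N$, and $F_l$ is nearly constant on the scale of $\sigma_k$. More precisely, Bernstein's inequality gives $\|F_l-F_l(\cdot-y)\|_4\lesssim2^{k+2N-l}\|f_l\|_4$ for $y\in\supp\sigma_k$. Hence
\[
\|F_lF_k-\sigma_k*(F_lf_k)\|_2\lesssim2^{k+2N-l}\|f_l\|_4\|f_k\|_4.
\]
The squares of these errors add up to $O(2^{-2N})\|f\|_4^4$. By \eqref{ann}, the spectrum of $F_lf_k$ lies in $|\xi|\ge2^{N-k-1}$, so $\|\sigma_k*(F_lf_k)\|_2\lesssim N^{-\beta}\|F_lf_k\|_2$. Finally,
\[
\sum_{k,l}\|F_lf_k\|_2^2=\int Q^2\sum_k|f_k|^2\lesssim\|Q\|_4^2\|f\|_4^2.
\]
We have shown that
\[
\|Q\|_4^4\lesssim N^{-3\beta+4\eps}\|f\|_4^4+N^{-2\beta}\|Q\|_4^2\|f\|_4^2.
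\]
Since $\|Q\|_4$ is finite, $\|Q\|_4\lesssim N^{-3\beta/4+\eps}\|f\|_4$.
\end{proof}

\subsection{All scales}
\begin{proof}[Proof of Theorem~\ref{thm_main}]
By density and Fatou's lemma, it suffices to estimate $T_\Omega^*f$ for $f$ as above. A truncated integral differs from a sum $\sum_{k_0\le k<k_1}\sigma_k*f$ by $O(\M_\Omega f)$. In that sum, we substitute
\[
f=P_{k-4}f+\sum_{N=4,8,16,\dots}(P_{k-2N}-P_{k-N})f.
\]
The kernels of $f\mapsto\sigma_k*P_{k-4}f$ are the dyadic dilates of one Schwartz function, whose integral is zero because that of $\Omega$ is. Their contribution is controlled by \eqref{CZ}.

For each $N$, we split the $k$'s into the $3N$ classes $\mathcal K$. By \eqref{ann}, for $k_0\in\mathcal K$,
\[
\sum_{k\in\mathcal K,\ k\ge k_0}F_k=P_{k_0-2N-1}T_{N,\mathcal K}f,
\]
and the right-hand side is $O(\M T_{N,\mathcal K}f)$. By Lemma~\ref{lemma_sep},
\[
\|T_\Omega^*f\|_p\lesssim\Big(1+\sum_{N=4,8,16,\dots}N^{1-\beta\gamma(p)+\eps}\Big)\|f\|_p.
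\]
When $\beta\gamma(p)>1$, the series converges for $\eps$ small.
\end{proof}

\section{The singular integral, counterexamples}
We now concentrate $\Omega$ near finitely many rational directions, and transfer the operator to the torus $\mathbb T^n=\R^n/\Z^n$. The use of transference, and case (b) in the proof below, come from \cite{GHR}. For $n=2$, case (a) gives the exponent found in \cite{H}.

\begin{theorem}\label{thm_ex}
Let $\beta>1$. Put $p_0=p_\beta$ if $n=2$, and $p_0=(2+\frac1{n-1})\beta$ if $n\ge3$. There is an even $\Omega\in\G_\beta$ such that $T_\Omega$ is unbounded on $L^p(\R^n)$ for every $p\in(1,\infty)$ outside $[p_0',p_0]$.
\end{theorem}

\begin{proof}
It is enough to show that for each $p>p_0$, the estimate
\begin{equation}\label{false}
\|T_\Omega\|_{L^p\to L^p}\le C\|\Omega\|_{\G_\beta}
\end{equation}
fails on the even functions in $\G_\beta$. Indeed, the sets $\{\Omega;\ \|T_\Omega\|_{L^p\to L^p}\le R\}$ are closed, convex and symmetric, so they are then nowhere dense. Baire's theorem gives one $\Omega$ for which $T_\Omega$ is unbounded for all rational $p>p_0$. The other exponents follow by interpolation with $L^2$ and duality.

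Let $m$ be large and $N=\lceil m^{1/\beta}\rceil$. Let $v_1,\dots,v_m\in\Z^n$ satisfy $|v_j|\lesssim m$, with any $n$ of them linearly independent. Put $\theta_j=v_j/|v_j|$. Let $b_{j,r}$ be the indicator of the two caps of radius $r$ around $\pm\theta_j$, normalized to have integral one. With signs $\epsilon_j$ to be chosen, set
\[
\Omega_m=\frac1m\sum_j\epsilon_j\big(b_{j,e^{-2N}}-b_{j,e^{-N}}\big).
\]

For a unit vector $\xi$, the integral of $b_{j,r}$ over $\{|\xi\cdot\theta|\le u\}$ is $O(u/r)$. Each index therefore contributes $O(N^\beta/m)=O(1)$ to \eqref{GS}. The determinant of any $n$ of the $\theta_j$ is at least $cm^{-n}$ in modulus. So all but at most $n-1$ indices satisfy $|\xi\cdot\theta_j|\ge c'm^{-n}$, which is much larger than $e^{-N}$. Together, those contribute $O(\log^\beta m)$. Thus
\begin{equation}\label{norm}
\|\Omega_m\|_{\G_\beta}\lesssim\log^\beta m.
\end{equation}

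Since $\Omega_m$ is even and bounded, $T_{\Omega_m}$ has the multiplier
\[
\mu(\xi)=\int_{S^{n-1}}\Omega_m(\theta)\log\frac{|\xi|}{|\xi\cdot\theta|}\dd\theta,
\]
which is continuous for $\xi\ne0$. Let $\xi\in\Z^n\setminus0$, and consider the integral of the logarithm against $b_{j,e^{-2N}}-b_{j,e^{-N}}$. If $\xi\cdot v_j=0$, it equals a number $\lambda=N+O(1)$, independent of $j$ and $\xi$ by rotation invariance. Otherwise, $u:=|\xi\cdot\theta_j|/|\xi|\gtrsim1/(m|\xi|)$. The integral is then $O(e^{-N}/u)$ if $u\ge2e^{-N}$, and it is $O(N)$ in any case. Therefore,
\[
\mu(\xi)=\frac\lambda m\sum_{j:\ \xi\cdot v_j=0}\epsilon_j+O\big(mNe^{-N}|\xi|\big).
\]
On $\mathbb T^n$, the projection on the frequencies with $\xi\cdot v_j=0$ is $E_jf(x)=\int_0^1f(x+tv_j)\dd t$. The main term of $\mu$ is thus a backprojection along $m$ families of closed geodesics. A multiplier has the same norm on $L^p$ and on $L^{p'}$. By \eqref{dL}, for every smooth $f$ on $\mathbb T^n$ with mean zero,
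\begin{equation}\label{low}
\|T_{\Omega_m}\|_{L^p\to L^p}\|f\|_{p'}\ge\frac\lambda m\Big\|\sum_j\epsilon_jE_jf\Big\|_1-CmNe^{-N}\sum_\xi|\xi||\hat f(\xi)|.
\end{equation}
In both cases below, the last sum grows polynomially in $m$, so the last term is negligible.

(a) Let $n\ge2$, and let $m$ be prime. We choose the $v_j$ as in \cite{BHPT}. The lattice $\Z(1,j,\dots,j^{n-1})+m\Z^n$ has covolume $m^{n-1}$. By Minkowski's theorem, it contains $v_j\ne0$ with all coordinates at most $m^{1-1/n}$ in modulus. Modulo $m$, this vector is a non-zero multiple of $(1,j,\dots,j^{n-1})$. By the Vandermonde determinant, any $n$ of the $v_j$ are independent.

Let $f_0$ be a fixed smooth bump, rescaled to have support in a ball of radius $\delta$ and integral one. Then $E_jf_0$ is supported in a tube of volume $O(|v_j|\delta^{n-1})$. Choose $\delta^{n-1}=cm^{-2+1/n}$ with $c$ so small that the $m$ tubes cover at most half of the torus. Take $\epsilon_j=1$ and $f=f_0-1$. Outside the tubes, $\sum E_jf=-m$. Since $\|f\|_{p'}\lesssim\delta^{-n/p}$, \eqref{low} gives
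\[
\|T_{\Omega_m}\|_{L^p\to L^p}\gtrsim N\delta^{n/p}\gtrsim m^{\frac1\beta-\frac{2n-1}{(n-1)p}}.
\]
In view of \eqref{norm}, \eqref{false} fails for $p>(2+\frac1{n-1})\beta$.

(b) Let $n=2$, $v_j=(j,-1)$, and $f=\sum_{j=1}^me^{2\pi i(x_1+jx_2)}$. Then $E_jf$ is the $j$-th term of that sum, and $\|f\|_{p'}\lesssim m^{1/p}$ by the usual estimate of the Dirichlet kernel. By Khintchine's inequality, $\|\sum\epsilon_jE_jf\|_1\gtrsim m^{1/2}$ for some signs. Then
\[
\|T_{\Omega_m}\|_{L^p\to L^p}\gtrsim m^{\frac1\beta-\frac12-\frac1p},
\]
and \eqref{false} fails when $\beta<2$ and $p>2\beta/(2-\beta)$. For $n=2$, cases (a) and (b) together cover all $p>p_\beta$.
\end{proof}

\begin{remark}\

(a) Since $p_0\to2\beta$ as $n\to\infty$, no open interval larger than the interval $((2\beta)',2\beta)$ of \cite{FGP} works in all dimensions. By Theorem~\ref{thm_main}, a larger one does work for $n=2$. The answer therefore depends on the dimension.

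(b) The exponent $1/4$ in Theorems \ref{thm_rev} and \ref{thm_bp} cannot be lowered. Otherwise, the proof of Theorem~\ref{thm_main} would contradict Theorem~\ref{thm_ex}.

(c) Lemma~\ref{lemma_pos} uses the linear order of the angles, through \eqref{sep}. This has no direct counterpart on $S^{n-1}$ for $n\ge3$, where we do not know whether the range of \cite{FGP} can be enlarged.
\end{remark}

\appendix
\section{Results used without proof}
Throughout, $1<r<\infty$.

\subsection{Classical inequalities}
A reference for this subsection is \cite{St}. Let $\mathcal K$ and $f_k$ be as in Lemma~\ref{lemma_sep}, and let $F_k$ have spectra in the annuli \eqref{ann}. Then, uniformly in $N$ and $\mathcal K$,
\begin{equation}\label{LP}
\Big\|\Big(\sum_{\mathcal K}|f_k|^2\Big)^{1/2}\Big\|_r\lesssim\|f\|_r,\qquad
\Big\|\sum_{\mathcal K}F_k\Big\|_r\lesssim\Big\|\Big(\sum_{\mathcal K}|F_k|^2\Big)^{1/2}\Big\|_r.
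\end{equation}
These are the Littlewood--Paley inequalities. They are uniform because the sums $\sum_{\mathcal K}\pm(P_{k-2N-i}-P_{k-N+i})$, $i=0,1$, satisfy the Mikhlin condition uniformly. The Fefferman--Stein inequality, applied on parallel lines, gives uniformly in $\theta$
\begin{equation}\label{FS}
\Big\|\Big(\sum|\M_\theta f_k|^2\Big)^{1/2}\Big\|_r\lesssim\Big\|\Big(\sum|f_k|^2\Big)^{1/2}\Big\|_r.
\end{equation}
If $\Psi\in\mathcal S(\R^2)$ has integral zero and $\Psi_k=2^{-2k}\Psi(2^{-k}\cdot)$, then $\sum\Psi_k$ is a smooth Calder\'on--Zygmund kernel, and Cotlar's inequality gives
\begin{equation}\label{CZ}
\Big\|\sup_{k_0<k_1}\Big|\sum_{k_0\le k<k_1}\Psi_k*f\Big|\Big\|_r\lesssim\|f\|_r.
\end{equation}

\subsection{Finitely many directions}
Katz \cite{K} proved that for arbitrary $\theta_1,\dots,\theta_m\in S^1$,
\begin{equation}\label{katz}
\big\|\max_j\M_{\theta_j}f\big\|_2\le C\log(2m)\|f\|_2.
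\end{equation}
Let $\Pi_1,\dots,\Pi_m$ be the Fourier projections on arbitrary disjoint planar sectors with vertex at the origin. By the conical square function estimate of Accomazzo, Di Plinio, Hagelstein, Parissis and Roncal \cite{ADHPR}, which extends the one of C\'ordoba \cite{Co} for equal sectors, $f\mapsto(\sum|\Pi_jf|^2)^{1/2}$ has norm at most $C_p\log(2m)$ on $L^p$ for $2\le p<4$. (They obtain a smaller power of the logarithm.) Its norm on $L^8$ is $O(m)$, since each $\Pi_j$ is built from two half-plane projections. Interpolating with $p$ close to $4$, we get for every $\eps>0$
\begin{equation}\label{conical}
\Big\|\Big(\sum_j|\Pi_jf|^2\Big)^{1/2}\Big\|_4\le C_\eps m^\eps\|f\|_4.
\end{equation}
The same then holds for double sectors.

\subsection{Transference}
Let $\mu$ be homogeneous of degree zero and continuous on $\R^n\setminus0$. By de Leeuw's theorem \cite{dL}, for every smooth $f$ on $\mathbb T^n$ with mean zero,
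\begin{equation}\label{dL}
\Big\|\sum_{\xi\in\Z^n\setminus0}\mu(\xi)\hat f(\xi)e^{2\pi ix\cdot\xi}\Big\|_{L^r(\mathbb T^n)}\le\|\mu(D)\|_{L^r(\R^n)\to L^r(\R^n)}\|f\|_{L^r(\mathbb T^n)}.
\end{equation}

\end{document}
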